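\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bu}{\mathbf u}
\newcommand{\bn}{\mathbf n}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Global existence and sharp decay for quasi-linear one-dimensional Klein-Gordon equations with integrable Cauchy data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $\Box u+u=P$ on the line, where $P$ is a quasi-linear cubic nonlinearity satisfying Delort's null condition. We prove that Cauchy data which are small in $L^1$, together with enough derivatives, generate global solutions decaying like $t^{-1/2}$, and we describe these solutions at infinity. No weight is imposed. The assumption is translation invariant and critical, and the result is false if $L^1$ is replaced by $L^q$, $q>1$. We write the solution as a sum of waves emitted from points, and control their interactions by a functional of Glimm type. The method also gives the scale invariant $L^1$--$L^\infty$ estimate for small solutions of the cubic Schr\"odinger equation.
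\end{abstract}

\section*{Introduction}

This paper is concerned with the long time behaviour of small solutions of
\begin{equation}\label{KG}
\Box u+u=P(\bu),\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1),\qquad t\ge0,\ x\in\R,
\end{equation}
where $\bu=(u,\partial_tu,\partial_xu,\partial_t\partial_xu,\partial_x^2u)$ and $P$ is cubic. Linear solutions decay like $t^{-1/2}$ as soon as the data and a few derivatives are integrable. Our purpose is to prove that, under the null condition, integrability is enough for the nonlinear problem too.

\medskip\noindent
In dimension at least three, global existence for small data is due to Klainerman \cite{Kl} and Shatah \cite{Sh}, and Shatah's theorem already applies to smooth integrable data. In dimension one a cubic term acts as a potential of size $1/t$, and small solutions may blow up \cite{KT}. Answering a question of H\"ormander \cite{H}, Delort \cite{D01} found a null condition which gives global existence and modified scattering for compactly supported data. When it fails there may be norm inflation \cite{D25}, or additional dissipation \cite{Su}. For semilinear equations see also \cite{HN08,LS}. Stingo \cite{St} removed the compact support in the quasi-linear cubic case, assuming that the data remain small in a Sobolev space after multiplication by $x$.

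\medskip\noindent
Less is known for weaker decay. For semilinear equations, without a null condition, Hou, Tao and Yin \cite{HTY} obtained almost global solutions with the weight $\langle x\rangle^{\alpha}$, $\alpha>\frac12$, in $L^2$. For quasi-linear equations and no weight, Huang, Ifrim and Tataru \cite{HIT} reached the lifespan $\varepsilon^{-4}$. For the cubic Schr\"odinger equation, Hayashi and Naumkin \cite{HN98} proved sharp decay with $\alpha>\frac12$; see \cite{KP,IT} for other proofs. Banica and Vega \cite{BV} treated sums of Dirac masses on a lattice. Recently Chen \cite{Ch} showed that the usual formula for modified scattering can fail for smooth integrable data, and gave a substitute in $L^2$. To our knowledge, the sharp decay for general small integrable data was not known, either for \eqref{KG} or for the cubic Schr\"odinger equation.

\medskip\noindent
The weighted theories rely on the fact that, for large $t$, the solution looks like one wave emitted from the origin, up to an error decaying like a power of $t$. An integrable datum such as $\sum\varepsilon_j\phi(x-x_j)$, with arbitrary $x_j$, has no such centre, and new bumps keep meeting at all time scales. Nor can one propagate the $L^1$ norm of the profile, because the logarithmic phase correction makes it grow.

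\medskip\noindent
Let us explain our method on the model equation $\partial_tv=\frac i2D^2v+i|v|^2v$, $D=-i\partial_x$. Set $f=e^{-itD^2/2}v$ and $\ell=\sqrt t$. We write
\[
\hat f(t,\xi)=\sum_\alpha e^{-iy_\alpha\xi}a_\alpha(t,\xi),
\]
where each $a_\alpha$ is bounded and varies on scales not smaller than $1/\ell$. We call each term an \emph{atom} with centre $y_\alpha$. The sharp decay follows if $\sum\|a_\alpha\|_\infty$ and the corresponding sums of derivatives stay bounded. Three atoms interact through a term of size $1/t$ with the phase $e^{i(y_1-y_2)(y_3-y_2)/t}$. If $|y_1-y_2|\ll\ell$, this term acts on the third atom as a \emph{real} potential, which does not change $\|a_3\|_\infty$. The same holds with $1$ and $3$ exchanged. If both distances are much larger than $\ell$, the term oscillates in time. So the cost of a pair of atoms, in a dyadic time interval, is proportional to
\[
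\|a_\alpha\|_\infty\|a_\beta\|_\infty\min\Big(\frac{|y_\alpha-y_\beta|}{\ell},\frac{\ell}{|y_\alpha-y_\beta|}\Big).
\]
This is summable over dyadic times, \emph{uniformly in the positions}. At the end of each interval we cut the error into new atoms.

The idea of charging each pair of waves once, when they meet, is borrowed from Glimm's work on conservation laws \cite{G}. We also use Shatah's normal forms, and stationary phase for the profile as in \cite{KP}. Our norm is a modulation space norm (see \cite{BGOR}) at the wave packet scale of \cite{IT}. For \eqref{KG} there is a second interaction, between waves of different velocities. It is not conservative and it loses a derivative. The null condition allows us to control it by a second sum of the same type, with $\ell$ replaced by $t$.

\numberwithin{equation}{section}
\section{Statement of the main results}

We assume that $P$ is smooth, real, affine in its last two arguments, and that
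\[
P(Z)=P_3(Z)+O(|Z|^5),\qquad Z\to0,
\]
with $P_3$ a homogeneous cubic polynomial. Let $\mathbf P$ be the symmetric trilinear form on $\mathbb C^5$ associated with $P_3$. Put $\hat h(\xi)=\int e^{-ix\xi}h\,dx$ and
\[
p(\xi)=\sqrt{1+\xi^2},\qquad \bn(\xi)=\frac1{2p}\,(1,\,ip,\,i\xi,\,-p\xi,\,-\xi^2),\qquad \Psi(\xi)=3p^3\,\mathbf P(\bn,\bar\bn,\bn).
\]
Thus $\Psi(\xi)$ is the coefficient of $e^{i\phi}$ in $P_3(\bu)$ when $u=\cos\phi$, $\phi=tp(\xi)+x\xi$.

\begin{defn}
$P$ satisfies the \emph{null condition} if $\Psi$ is real valued.
\end{defn}

\noindent This is the condition of \cite{D01,St}: the function $\Phi$ of \cite{St} equals $8\Im\Psi$ at the corresponding point of the hyperbola $\omega_0^2-\omega_1^2=1$.

\begin{thm}[Main Theorem]\label{main}
Assume the null condition. There are $N\in\mathbb N$ and $\varepsilon_0,C>0$ such that, for real data with
\[
\varepsilon:=\|u_0\|_{W^{N+1,1}}+\|u_1\|_{W^{N,1}}\le\varepsilon_0,
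\]
problem \eqref{KG} has a unique solution $u\in C^0([0,\infty[;H^N)\cap C^1([0,\infty[;H^{N-1})$, and
\begin{equation}\label{decay}
\|\bu(t)\|_{L^\infty}\le C\varepsilon(1+t)^{-1/2}.
\end{equation}
Moreover, there are a continuous function $a_\infty$, vanishing outside $]-1,1[$ and bounded by $C\varepsilon$, and a real function $\vartheta$, such that, uniformly in $x$ as $t\to\infty$,
\begin{equation}\label{asym}
u(t,x)=t^{-1/2}\Re\Big[a_\infty\Big(\frac xt\Big)e^{i\sqrt{t^2-x^2}+i\vartheta(t,x/t)}\Big]+o(t^{-1/2}).
\end{equation}
For every $z\in\,]-1,1[$,
\begin{equation}\label{phase}
\lim_{t\to\infty}\frac{\vartheta(t,z)}{\log t}=-\sqrt{1-z^2}\;\Psi\Big(\frac{-z}{\sqrt{1-z^2}}\Big)|a_\infty(z)|^2 .
\end{equation}
\end{thm}

\begin{remark}
(i) By interpolation, the hypothesis holds if the data are small in a high Sobolev space and in $L^2(\langle x\rangle^{2\alpha}dx)$ for some $\alpha>\frac12$. The case $\alpha=1$ contains the data of \cite{St}.

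(ii) The exponent $1$ is optimal. For $P=u-\sin u$, the data $(0,4\lambda/\cosh\lambda x)$, $0<\lambda<1$, generate time periodic breathers. Their $W^{N,q}$ norm is $O(\lambda^{1-1/q})$, so \eqref{decay} fails for small data in $W^{N,q}$ whenever $q>1$. Their $L^1$ norm is $4\pi$, so smallness cannot be dropped either.

(iii) We obtain no rate in \eqref{asym} and \eqref{phase}, and we do not optimise $N$. As in \cite{St}, quadratic and quartic terms are not allowed.
\end{remark}

\begin{thm}\label{nls}
There are $\varepsilon_0,C>0$ such that, if $v_0\in L^1\cap L^2$ and $\|v_0\|_{L^1}\le\varepsilon_0$, the solution of $i\partial_tv+\frac12\partial_x^2v=\pm|v|^2v$, $v(0)=v_0$, satisfies $\|v(t)\|_{L^\infty}\le Ct^{-1/2}\|v_0\|_{L^1}$ for all $t>0$.
\end{thm}

\noindent We write $p$ also for the operator $p(D)$. Fix $s=20$ and set
\[
w=pu-i\partial_tu,\qquad f=e^{-itp}p^sw .
\]
Then
\begin{equation}\label{profile}
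\bu=2\Re\,\bn(D)w,\qquad \partial_tf=-ie^{-itp}p^sP(\bu).
\end{equation}
Fix $\varphi\in C_0^\infty(]-1,1[)$ with $\sum_{n\in\mathbb Z}\varphi(\cdot-n)=1$. For $\ell>0$, define the Banach space $X_\ell$ by
\[
\|h\|_{X_\ell}=\sum_{y\in\ell\mathbb Z}\big\|\mathcal F\big(\varphi((\cdot-y)/\ell)\,h\big)\big\|_{L^\infty}.
\]

\begin{thm}[Bootstrap Theorem]\label{boot}
There are $N$, $C_1\ge1$ and $M_0>0$ with the following property. Let $C_1\varepsilon\le M\le M_0$, and let $u$ be a solution on $[0,t^*]$ such that
\begin{equation}\label{hyp}
\|f(t)\|_{X_{\sqrt{1+t}}}\le M,\qquad 0\le t\le t^*.
\end{equation}
Then \eqref{hyp} holds with $M$ replaced by $C_1(\varepsilon+M^3)$.
\end{thm}

\noindent Section 2 contains energy estimates, and Section 3 introduces atoms. In Section 4 we reduce \eqref{profile} to a model equation on a dyadic time interval. In Section 5 we study that equation and prove the three theorems. Implicit constants never depend on $M$, $\varepsilon$, $t^*$ or the time interval.

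\section{Localised energy estimates}

For $L\ge1$ let $\rho_y(x)=\langle(x-y)/L\rangle^{-2}$, and set
\[
\|h\|_{Y_L}=L^{-1}\int\|\rho_yh\|_{L^2}\,dy,\qquad \|h\|_{Y_L^j}=\|p^jh\|_{Y_L}.
\]
These norms are translation invariant. By the Minkowski and Cauchy-Schwarz inequalities, and by the Sobolev inequality on unit intervals,
\begin{equation}\label{Yemb}
\|h\|_{L^2}+L^{-1/2}\|h\|_{L^1}\lesssim\|h\|_{Y_L}\lesssim\|h\|_{W^{1,1}}.
\end{equation}
A multiplier $m(D)$ with $|m^{(j)}|\lesssim L^j$ for $j\le2$ is bounded on $L^2(\rho_y^{-2}dx)$ by the Leibniz rule. By duality it is bounded on $L^2(\rho_y^2dx)$, hence on $Y_L$. So $e^{\pm itp}$ is bounded on $Y_L$ for $0\le t\le4L$, and $\|h\|_{Y^j_L}$ is equivalent to $\sum_{i\le j}\|\partial^ih\|_{Y_L}$.

The weight is essentially constant on unit intervals. The Moser product and commutator estimates, applied on each such interval, therefore hold with the weight $\rho_y$. In particular, for $\bu$ bounded,
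\begin{equation}\label{moser}
\|P(\bu)\|_{Y_L^s}\lesssim\|\bu\|_\infty^2\|\bu\|_{Y_L^s},\qquad \|(P-P_3)(\bu)\|_{Y_L^s}\lesssim\|\bu\|_\infty^4\|\bu\|_{Y_L^s}.
\end{equation}

\begin{prop}\label{energy}
If $\|\bu(t)\|_\infty\lesssim M(1+t)^{-1/2}$ on $[0,t^*]$, with $M$ small, then
\[
\|w(t)\|_{Y_L^{N-1}}\lesssim\varepsilon(1+t)^{CM^2},\qquad 0\le t\le\min(t^*,4L).
\]
\end{prop}

\begin{proof}
Write $P=P^0+g^{01}\partial_t\partial_xu+g^{11}\partial_x^2u$. The coefficients depend on $(u,\partial_tu,\partial_xu)$. The $g^{ij}$ and their first derivatives in $t,x$ are $O(\|\bu\|_\infty^2)$, as one sees by using the equation to express $\partial_t^2u$. Let
\[
E_y=\sum_{j<N}\int\rho_y^2\big[(\partial_x^j\partial_tu)^2+(1+g^{11})(\partial_x^{j+1}u)^2+(\partial_x^ju)^2\big]dx .
\]
Apply $\partial_x^j$ to the equation, multiply by $\rho_y^2\partial_x^j\partial_tu$, and integrate by parts, as in \cite[Ch.~6]{H}. Since $|\rho_y'|\le2\rho_y/L$, the weighted Moser estimates give $E_y'\le C(L^{-1}+\|\bu\|_\infty^2)E_y$. Apply Gronwall's lemma, integrate $L^{-1}E_y^{1/2}$ in $y$, and use \eqref{Yemb} at $t=0$.
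\end{proof}

\section{Atoms and multilinear operators}

In this section $T\ge1$, $\ell=\sqrt T$, $T\le t\le4T$, $X=X_\ell$ and $Y=Y_T$. We fix an even $\chi\in C_0^\infty(]-2,2[)$, equal to $1$ on $[-1,1]$, with $0\le\chi\le1$, and we put $\chi^c=1-\chi$.

\subsection{Definitions and linear estimates}

\begin{defn}
For $a\in C^k(\R)$ set
\[
|a|'_k=\sum_{1\le j\le k}\ell^{-j}\|a^{(j)}\|_\infty,\qquad |a|_k=\|a\|_\infty+|a|_k'.
\]
The \emph{atom} $[a]_y$, with centre $y\in\R$ and amplitude $a$, is the distribution whose Fourier transform is $e^{-iy\xi}a(\xi)$.
\end{defn}

\noindent The next two lemmas are proved in the appendix.

\begin{lem}\label{atoms}
\emph{(i)} One has $\|\hat h\|_\infty\le\|h\|_X\lesssim\|h\|_{L^1}$ and $\|[a]_y\|_X\lesssim|a|_2$. Every $h\in X$ is a countable sum of atoms with $\sum|a_\alpha|_6\lesssim\|h\|_X$.

\emph{(ii)} The function $\psi=p^{-3}e^{itp}[a]_y$ satisfies
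\[
\|\psi\|_\infty\lesssim T^{-1/2}|a|_2,\qquad \|(x-y+tp'(D))\psi\|_\infty\lesssim|a|_3 .
\]

\emph{(iii)} $\|[a]_y\|_X\lesssim\ell\sum_{j\le2}\|e^{itp}[\ell^{-j}a^{(j)}]_y\|_\infty$.
\end{lem}

\noindent By (i), comparable values of $\ell$ give equivalent norms, and multipliers with two bounded derivatives act on $X$. By (i) and (ii),
\begin{equation}\label{disp}
\|p^{-3}e^{itp}h\|_\infty\lesssim T^{-1/2}\|h\|_X .
\end{equation}
Hence \eqref{hyp} implies $\|\bu(t)\|_\infty\lesssim M(1+t)^{-1/2}$ (for $t\le1$, use that $p^{-3}$ is integrable), and Proposition \ref{energy} applies.

\begin{lem}\label{fresnel}
For $\tau>0$ and $A\in C^4(\R^2)$ with bounded derivatives, in the sense of oscillatory integrals,
\[
\Big|\iint e^{-i\tau(\eta-\eta_*)(\sigma-\sigma_*)}A\,d\eta\,d\sigma-\frac{2\pi}\tau A(\eta_*,\sigma_*)\Big|\lesssim\frac1\tau\sum_{1\le j\le4}\tau^{-j/2}\|\nabla^jA\|_\infty .
\]
\end{lem}

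\subsection{Trilinear estimates}

Let $\Lambda=T^\mu$, with $\mu>0$ small. We write $A\lessapprox B$ for $A\lesssim\Lambda^CB$, where the exponent $C$ depends neither on $\mu$ nor on $N$. We use the variables
\[
\xi_1=\xi-\sigma,\qquad\xi_2=\xi-\eta-\sigma,\qquad\xi_3=\xi-\eta .
\]
In these variables
\begin{equation}\label{Phi}
\Phi:=p(\xi_1)-p(\xi_2)+p(\xi_3)-p(\xi)=-\eta\sigma\int_0^1\!\!\int_0^1p''(\xi-a\eta-b\sigma)\,da\,db,\qquad p''=p^{-3}.
\end{equation}
Define
\[
\mathcal F\,\cT_q(f_1,f_2,f_3)(\xi)=\iint e^{it\Phi}q\,\hat f_1(\xi_1)\overline{\hat f_2(\xi_2)}\hat f_3(\xi_3)\,d\eta\,d\sigma ,
\]
and abbreviate $\cT_q(h,h,h)$ to $\cT_q(h)$. Then $e^{itp}\cT_q$ is a trilinear Fourier multiplier applied to $(v_1,\bar v_2,v_3)$, where $v_j=e^{itp}f_j$. The three other patterns of conjugation, with zero, two or three conjugates, give operators $\cT^\iota_q$ with phases $\Phi_\iota$.

We denote by $\cS$ the class of symbols supported in a ball of radius $C\Lambda$ such that
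\[
|\partial_\xi^a\partial_\eta^b\partial_\sigma^cq|\lessapprox(|\eta|+T^{-1})^{-b}(|\sigma|+T^{-1})^{-c}.
\]
Only boundedly many derivatives will be used. Let $\|q\|_{\mathsf A}$ be the total variation of the measure of which $q$ is the Fourier transform. This is an algebra norm. A dyadic decomposition in $\eta$ and $\sigma$ has $O(\log^2(2T))$ pieces, so $\|q\|_{\mathsf A}\lessapprox1$ for $q\in\cS$.

\begin{lem}\label{tri}
Let $q\in\cS$.

\emph{(i)} For every pattern of conjugation, and every ordering of the arguments,
\[
T^{-1/2}\|\cT_q(f_1,f_2,f_3)\|_X\lesssim\|\cT_q(f_1,f_2,f_3)\|_Y\lessapprox T^{-1}\|f_1\|_Y\|f_2\|_X\|f_3\|_X .
\]

\emph{(ii)} If $q$ is supported in $|\eta\sigma|\le2\theta/\ell$, with $\theta\ge1$, then
\[
\|\cT_q(f_1,f_2,f_3)\|_X\lessapprox\theta^2T^{-1}\|f_1\|_X\|f_2\|_X\|f_3\|_X .
\]
\end{lem}

\begin{proof}
We may multiply $q$ by $p(\xi_j)^3$ without leaving $\cS$. The multiplier is an average of products of translates. So (i) follows from \eqref{Yemb} and \eqref{disp}. In the same way,
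\[
\|e^{itp}\cT_q(f_1,f_2,f_3)\|_\infty\lessapprox T^{-3/2}\prod\|f_j\|_X .
\]

For (ii) we may assume $f_j=[a_j]_{y_j}$ with $|a_j|_6\le1$. Regard $\cT_q(f_1,f_2,f_3)$ as an atom with centre $y_1-y_2+y_3$, and apply $\ell^{-1}\partial_\xi$ to its amplitude, at fixed $(\eta,\sigma)$. Either some $a_j$ is replaced by $\ell^{-1}a_j'$, or $q$ is replaced by $\ell^{-1}(\partial_\xi+it\partial_\xi\Phi)q$. By \eqref{Phi}, the latter symbol belongs to $\theta\cS$. Do this at most twice, and use the last displayed bound with Lemma \ref{atoms}(iii).
\end{proof}

\section{Reduction to a model equation}

We assume \eqref{hyp} and work on $I=[T,4T]\cap[0,t^*]$, where $T\ge T_0$ is large. Set
\[
\delta=\tfrac1{200},\qquad\ell_0=T^{2/5},\qquad\ell=T^{1/2},\qquad\ell_1=T^{11/20}.
\]
We choose $\mu$ so small that each of the finitely many losses $\Lambda^C$ below is at most $T^{\delta}$. We then choose $N$ with $\mu(N-s-5)\ge2$, then $T_0$, and finally $M_0$. In particular, Proposition \ref{energy} gives $\|w\|_{Y^{N-1}}\lesssim M\Lambda$ on $I$.

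\subsection{Statement of the result}

By \eqref{profile}, the part of $\partial_tf$ which is cubic with exactly one conjugate is $i\cT_c(f)$, where
\[
c(\xi_1,\xi_2,\xi_3)=-\frac3{4\pi^2}\,\frac{p(\xi)^s}{p(\xi_1)^sp(\xi_2)^sp(\xi_3)^s}\,\mathbf P\big(\bn(\xi_1),\overline{\bn(\xi_2)},\bn(\xi_3)\big).
\]
This symbol is symmetric in $\xi_1,\xi_3$. The linear form $\mathbf P(\bn(\zeta),\overline{\bn(\zeta)},\cdot)$ is real, and $\Im\bn(\xi)=\frac12(0,1,p'(\xi),0,0)$. So $\Im c(\zeta,\zeta,\xi)$ is an affine function of $p'(\xi)$. By the null condition it vanishes at $\xi=\zeta$, and therefore
\begin{equation}\label{imc}
\Im c(\zeta,\zeta,\xi)=B(\zeta)\big(p'(\xi)-p'(\zeta)\big),
\end{equation}
with $B$ a symbol of order at most $2-2s$. Put
\[
c_\Lambda=c\prod_j\chi(\xi_j/\Lambda),\qquad B_\Lambda=p^6B\,\chi(\cdot/\Lambda)^2,\qquad\gamma(\xi)=c_\Lambda(\xi,\xi,\xi),\qquad\tau=tp''(\xi).
\]
The function $\gamma$ is real, and all its derivatives are $O(\langle\xi\rangle^{-37})$, uniformly in $\Lambda$.

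The interaction of waves with close velocities will be described by
\begin{equation}\label{N}
\mathcal F\cN(f_1,f_2,f_3)(\xi)=\gamma(\xi)\iint e^{-i\tau\eta\sigma}\chi(\ell_0\eta)\chi(\ell_0\sigma)\hat f_1(\xi_1)\overline{\hat f_2(\xi_2)}\hat f_3(\xi_3)\,d\eta\,d\sigma .
\end{equation}
For the remaining interaction we use the variable $\zeta=(\xi_1+\xi_2)/2$, so that $\xi_{1,2}=\zeta\pm\eta/2$, and the function $v=p^{-3}e^{itp}f$. Set
\begin{gather*}
k^0=2\chi^c(\ell_0(\xi-\zeta))\,p(\zeta)^6\Re c_\Lambda(\zeta,\zeta,\xi),\qquad k^1=2i\chi(\xi/\Lambda)\big(p'(\xi)-p'(\xi_1)\big)B_\Lambda(\xi_2),\\
K^j(t,\xi,\eta)=e^{-it\eta p'(\xi)}\chi(\ell_1\eta)\int k^j\,\hat v(\xi_1)\overline{\hat v(\xi_2)}\,d\zeta .
\end{gather*}
We define a linear operator $\cW$ and its symbol $W=W^0+W^1$ by
\[
\widehat{\cW h}(\xi)=\int(K^0+K^1)\,\hat h(\xi-\eta)\,d\eta,\qquad W^j(t,y,\xi)=\int e^{iy\eta}K^j\,d\eta .
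\]
Changing $\eta$ into $-\eta$ shows that $W^0$ \emph{is real}.

\begin{thm}[Reformulation of the equation]\label{reform}
There is a function $g$ on $I$ such that
\[
\partial_tg=i\cN(g,g,g)+i\cW g+R,\qquad\|f-g\|_X+T\|R\|_X\lesssim M^3T^{-\delta}.
\]
\end{thm}

\subsection{Normal forms}

\begin{proof}[Proof of Theorem \ref{reform}]
We call a term \emph{negligible} if its $X$ norm is $\lessapprox M^3T^{-1-1/100}$.

\emph{Step 1: truncation.} By \eqref{moser}, $\|\partial_tf\|_Y\lessapprox M^3/T$ and the contribution of $P-P_3$ is negligible. Moreover,
\[
\|P_3(\bu)-P_3(\chi(D/\Lambda)\bu)\|_{Y^s}\lesssim\Lambda^{s+2-N}(M\Lambda)^3\le M^3T^{-2}.
\]
Hence, up to negligible terms, $\partial_tf=i\cT_{c_\Lambda}(f)+i\sum_\iota\cT^\iota_{c_\iota}(f)$, with $c_\iota\in\cS$.

\emph{Step 2: a first normal form.} The Minkowski inequality gives $(p(a)+p(b)+p(c))^2\ge p(a+b+c)^2+8$. So $|\Phi_\iota|\gtrsim\Lambda^{-1}$ on the support of $c_\iota$, and $c_\iota/\Phi_\iota\in\cS$. Let $q_1=c_\Lambda\chi(T^{49/100}\eta\sigma)$. By \eqref{Phi}, $(c_\Lambda-q_1)/\Phi\in T^{49/100}\cS$. Put
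\[
\mathcal B_1=\cT_{(c_\Lambda-q_1)/\Phi}(f)+\sum_\iota\cT^\iota_{c_\iota/\Phi_\iota}(f),\qquad f^1=f-\mathcal B_1 .
\]
Lemma \ref{tri}(i) gives $\|\mathcal B_1\|_Y\lessapprox M^3T^{-51/100}$ and $\|\mathcal B_1\|_X\lessapprox M^3T^{-1/100}$. It also shows that the terms of $\partial_t\mathcal B_1$ which contain $\partial_tf$ are negligible, and so is $\cT_{q_1}(f)-\cT_{q_1}(f^1)$. In these estimates $\partial_tf$ and $\mathcal B_1$ are measured in $Y$. Thus $\partial_tf^1=i\cT_{q_1}(f^1)$ up to negligible terms. Lemma \ref{tri}(ii), with $\theta=T^{1/100}$, now gives
\[
\|\partial_tf^1\|_X\lessapprox M^3T^{-1+2/100}.
\]

\emph{Step 3: a second normal form.} Let
\[
\kappa=\chi(\ell_0\eta)\chi(\ell_0\sigma)+\chi(\ell_1\eta)\chi^c(\ell_0\sigma)+\chi(\ell_1\sigma)\chi^c(\ell_0\eta).
\]
On the support of $c_\Lambda\kappa$ one has $|\eta\sigma|\le1/\ell$, hence $q_1\kappa=c_\Lambda\kappa$. On the support of $1-\kappa$, both $|\eta|$ and $|\sigma|$ are at least $1/\ell_1$, and one of them is at least $1/\ell_0$. So $q_1(1-\kappa)/\Phi\in T^{19/20}\cS$. Put
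\[
g=f^1-\cT_{q_1(1-\kappa)/\Phi}(f^1).
\]
By Lemma \ref{tri}(ii), $\|g-f^1\|_X\lessapprox M^3T^{-3/100}$, and the terms of $\partial_t(g-f^1)$ which contain $\partial_tf^1$ are negligible. Therefore $\partial_tg=i\cT_{c_\Lambda\kappa}(f^1)$ up to negligible terms. By symmetry, the last two terms of $\kappa$ give the same contribution.

\emph{Step 4: freezing the symbols.} We can now use Lemma \ref{tri}(ii) with $\theta=1$. It allows us to replace any argument $f^1$ by $f$ or by $g$, and to modify the symbol by an element of $T^{-1/100}\cS$ supported in $|\eta\sigma|\le2/\ell$.

In the first term of $\kappa$ we replace $c_\Lambda e^{it\Phi}$ by $\gamma e^{-i\tau\eta\sigma}$. By \eqref{Phi}, this changes the symbol by an element of $T\ell_0^{-3}\cS=T^{-1/5}\cS$. We obtain $\cN(g,g,g)$.

In the second term, counted twice, we take the arguments $(f,f,g)$ and make the following replacements.
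\begin{itemize}
\item We replace $p(\xi_3)-p(\xi)$ by $-\eta p'(\xi)$ in the phase. The error is in $T\ell_1^{-2}\cS$.
\item We replace $c_\Lambda$ by $c_\Lambda(\zeta,\zeta,\xi)$, and exchange $\zeta,\xi_1,\xi_2$ in smooth factors as needed. The errors are in $\ell_1^{-1}\cS$.
\item In the real part we replace $\chi^c(\ell_0\sigma)$ by $\chi^c(\ell_0(\xi-\zeta))$. The error is in $\ell_0\ell_1^{-1}\cS$.
\item In the imaginary part we replace $\chi^c(\ell_0\sigma)$ by $1$. By \eqref{imc}, the error is in $\ell_0^{-1}\cS$.
\end{itemize}
The result is $\cW g$.
\end{proof}

\subsection{The operator $\cW$}

From now on we write $\omega(r)=\min(r,1/r)$, with $\omega(0)=0$.

\begin{lem}\label{W}
For $t\in I$ and $j=0,1$,
\begin{gather}
|W^0|\lesssim\langle\xi\rangle M^2/T,\qquad|W^1|\lesssim M^2/T,\label{W1}\\
|W^j(t,y,\cdot)|_6'+\ell\|\partial_yW^j\|_\infty\lesssim M^2T^{-1-\delta},\label{W2}\\
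\|\cW[a]_y-[W(t,y,\cdot)a]_y\|_X\lesssim M^2T^{-1-\delta}|a|_3 .\label{W3}
\end{gather}
If $f(t)=\sum[A_\beta]_{y_\beta}+h$ with $\sum|A_\beta|_3\lesssim M$, then
\begin{equation}\label{W4}
|W^1(t,y,\xi)|\lesssim\frac MT\Big(\sum_\beta|A_\beta|_3\,\omega\Big(\frac{|y-y_\beta|}T\Big)+\|h\|_X+MT^{-\delta}\Big).
\end{equation}
Finally, the propagator $U(t,t')$ of $\partial_t-i\cW$ is bounded on $X$, uniformly in $T$ and in $t'\le t$ in $I$.
\end{lem}

\begin{proof}
Let $z=y-tp'(\xi)$. For any symbol $k(\eta,\zeta)$, \eqref{disp} gives
\begin{equation}\label{bil}
\Big|\iint e^{iz\eta}k\,\hat v(\xi_1)\overline{\hat v(\xi_2)}\,d\eta\,d\zeta\Big|\lesssim\|k\|_{\mathsf A}\|v\|_\infty^2\lesssim\|k\|_{\mathsf A}M^2/T .
\end{equation}
The cut-offs have bounded $\mathsf A$ norm, and $\|p^6\Re c_\Lambda(\cdot,\cdot,\xi)\|_{\mathsf A}\lesssim\langle\xi\rangle$ as a function of $\zeta$. This bounds $W^0$. Next,
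\begin{equation}\label{Wprod}
W^1=8\pi^2i\,\chi(\xi/\Lambda)\;\chi(\ell_1D)\Big[\big(p'(\xi)-p'(D)\big)v\cdot\overline{B_\Lambda(D)v}\Big](z),
\end{equation}
and both factors in the bracket are $O(MT^{-1/2})$. This proves \eqref{W1}.

In \eqref{bil}, each application of $\ell^{-1}\partial_\xi$ or $\ell\partial_y$ to $W^j$ gains, up to $\Lambda^C$, one of the factors $T/(\ell\ell_1)$, $\ell_0/\ell$, $1/\ell$, $\ell/\ell_1$. All of them are at most $T^{-1/20}$, which gives \eqref{W2}.

The amplitude of the difference in \eqref{W3} is the integral defining $W$, with the extra factor $(a(\xi-\eta)-a(\xi))\chi(\ell_1\eta/2)$. The $\mathsf A$ norm of this function of $\eta$ is $O(|a|_1\ell/\ell_1)$, by the embedding $H^1\subset\mathsf A$ after rescaling. Differentiating at most twice in $\xi$, we get \eqref{W3}.

To prove \eqref{W4}, we decompose the first factor in \eqref{Wprod}. The term $h$ is handled by \eqref{disp}. Let $v_\beta=p^{-3}e^{itp}[A_\beta]_{y_\beta}$. At the point $x=z+x'$,
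\[
t\big(p'(\xi)-p'(D)\big)v_\beta=(y-y_\beta+x')v_\beta-\big(x-y_\beta+tp'(D)\big)v_\beta .
\]
Lemma \ref{atoms}(ii), applied to $A_\beta$ and to $(p'(\xi)-p')A_\beta$, therefore gives
\[
\big|(p'(\xi)-p'(D))v_\beta(z+x')\big|\lesssim T^{-1/2}|A_\beta|_3\min\Big(\frac{|y-y_\beta|+|x'|+\ell}T,\ 1,\ \frac T{|z+x'-y_\beta|}\Big).
\]
We integrate in $x'$ against the kernel of $\chi(\ell_1D)$. If $|y-y_\beta|\le16T$ we use the first bound. Otherwise we use the third for $|x'|\le|y-y_\beta|/4$, and the second elsewhere. The minimum then contributes $O(\omega(|y-y_\beta|/T)+\ell_1/T)$, and \eqref{W4} follows.

Since $W$ has compact support in $\xi$, the operator $\cW$ is bounded on $X$, and $\mathsf U=\sup\|U(t,t')\|$ is finite. For $|a|_6\le1$, let $h(t)=[a\exp(i\int_{t'}^tW^0(t'',y,\cdot)dt'')]_y$. As $W^0$ is real, \eqref{W1}--\eqref{W3} give $\|h\|_X\lesssim1$ and $\|(\partial_t-i\cW)h\|_X\lesssim M^2/T$. Duhamel's formula and Lemma \ref{atoms}(i) yield $\mathsf U\le C+CM^2\mathsf U$.
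\end{proof}

\section{Study of the model equation and end of the proof}

\subsection{Interaction of three atoms}

Given three atoms $[a_j]_{y_j}$, we write $y_{jk}=y_j-y_k$, $r_{jk}=|y_{jk}|/\ell$, and
\[
\Pi=\prod_j|a_j|_6,\qquad\Pi'=\sum_j|a_j|'_6\prod_{k\ne j}|a_k|_6+T^{-\delta}\Pi .
\]
With $\eta_*=y_{12}/\tau$ and $\sigma_*=y_{32}/\tau$, we set
\begin{gather*}
H=2\pi\gamma(\xi)\chi(\ell_0\eta_*)\chi(\ell_0\sigma_*)\,a_1(\xi-\sigma_*)\,\overline{a_2(\xi-\eta_*-\sigma_*)}\,a_3(\xi-\eta_*),\\
\mathsf N_0=\tau^{-1}e^{iy_{12}y_{32}/\tau}H .
\end{gather*}
Recall that $1/\tau=p(\xi)^3/t$. In what follows, the powers of $\langle\xi\rangle$ which come from $1/\tau$ are always absorbed by $\gamma$, with a large margin. No factor $\Lambda$ is lost.

\begin{lem}\label{three}
One has $\|\mathsf N_0\|_\infty\lesssim\Pi/T$, $|\mathsf N_0|_2'\lesssim\Pi'/T$, and
\[
\big\|\cN([a_1]_{y_1},[a_2]_{y_2},[a_3]_{y_3})-[\mathsf N_0]_{y_1-y_2+y_3}\big\|_X\lesssim\Pi'/T .
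\]
In particular, $\|\cN(f_1,f_2,f_3)\|_X\lesssim T^{-1}\prod\|f_j\|_X$.
\end{lem}

\begin{proof}
On the support of $H$, all $\xi$-derivatives of $\eta_*$ and $\sigma_*$ are $O(1/\ell_0)$. Those of $y_{12}y_{32}/\tau$ are $O(T/\ell_0^2)=O(T^{1/5})$. This gives the bounds on $\mathsf N_0$.

By \eqref{N}, the amplitude of $\cN$ with respect to the centre $y_1-y_2+y_3$ is
\[
\mathsf N=\gamma\iint e^{i(-\tau\eta\sigma+y_{12}\sigma+y_{32}\eta)}\chi(\ell_0\eta)\chi(\ell_0\sigma)\,a_1(\xi_1)\overline{a_2(\xi_2)}a_3(\xi_3)\,d\eta\,d\sigma .
\]
The phase equals $-\tau(\eta-\eta_*)(\sigma-\sigma_*)+y_{12}y_{32}/\tau$. So Lemma \ref{fresnel} gives $\|\mathsf N-\mathsf N_0\|_\infty\lesssim\Pi'/T$.

Applying $\ell^{-1}\partial_\xi$ to $\mathsf N$ produces integrals of the same form. In each of them either an $a_j$ is differentiated, or there is a factor $\ell^{-1}$, or there is a factor $\ell^{-1}tp'''\eta\sigma=O(T^{-3/10})$. Lemma \ref{fresnel} then gives $|\mathsf N|_2'\lesssim\Pi'/T$. We conclude by Lemma \ref{atoms}(i).
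\end{proof}

\subsection{Evolution on a dyadic interval}

Suppose that
\begin{equation}\label{dec}
f(T)=\sum_\alpha[a_\alpha]_{y_\alpha},\qquad\sum_\alpha|a_\alpha|_6\le M .
\end{equation}
Put $m_\alpha=\|a_\alpha\|_\infty$, and define the \emph{interaction rate}
\begin{equation}\label{D}
\cD=M\sum_\alpha|a_\alpha|_6'+\sum_{\alpha,\beta}m_\alpha m_\beta\Big[\omega\Big(\frac{|y_{\alpha\beta}|}\ell\Big)+\omega\Big(\frac{|y_{\alpha\beta}|}T\Big)\Big]+M^2T^{-\delta}.
\end{equation}
One has $\cD\lesssim M^2$. Since $\omega\le1$, replacing $m_\alpha$ by $|a_\alpha|_6$ in \eqref{D} changes $\cD$ by a bounded factor only.

\begin{prop}\label{step}
There is a real function $\Theta(t,y,\xi)$, vanishing at $t=T$, such that on $I$
\begin{equation}\label{Theta}
|\Theta(t,y,\cdot)|'_6\lesssim\cD,\qquad\ell|\partial_y\Theta|\lesssim M^2,
\end{equation}
and such that $A_\alpha(t)=e^{i\Theta(t,y_\alpha,\cdot)}a_\alpha$ and $F=\sum[A_\alpha]_{y_\alpha}$ satisfy
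\[
\|f(t)-F(t)\|_X\lesssim M\cD .
\]
\end{prop}

\begin{proof}
\emph{Step 1: the phase.} For a pair $(\alpha,\beta)$ and $y\in\R$, set
\[
d_{\alpha\beta}=y-\tfrac12(y_\alpha+y_\beta),\qquad\zeta_{\alpha\beta}=\xi-d_{\alpha\beta}/\tau .
\]
Define
\begin{multline}\label{V}
V(t,y,\xi)=\frac{2\pi\gamma(\xi)}\tau\sum_{\alpha,\beta}\chi\Big(\frac{y_{\alpha\beta}}\ell\Big)\Big(2-\chi\Big(\frac{d_{\alpha\beta}}\ell\Big)\Big)\chi\Big(\frac{\ell_0d_{\alpha\beta}}\tau\Big)\\
\times e^{-iy_{\alpha\beta}\zeta_{\alpha\beta}}a_\alpha(\zeta_{\alpha\beta})\overline{a_\beta(\zeta_{\alpha\beta})} .
\end{multline}
Exchanging $\alpha$ and $\beta$ shows that $V$ is real. Clearly $|V|+\ell|\partial_yV|\lesssim M^2/T$. A derivative $\ell^{-1}\partial_\xi$ either falls on an amplitude, or produces a factor $O(1/\ell)$, or produces a factor $O(r_{\alpha\beta})$. As $r_{\alpha\beta}\le2$ in the sum, $r_{\alpha\beta}\lesssim\omega(r_{\alpha\beta})$. Hence $|V(t,y,\cdot)|_6'\lesssim\cD/T$.

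We take $\Theta=\int_T^t(V+W^0)\,dt'$. Then \eqref{Theta} follows from these bounds and \eqref{W2}. By the Leibniz rule and \eqref{W1},
\begin{equation}\label{A}
\|A_\alpha\|_\infty=m_\alpha,\qquad|A_\alpha|_6'\le|a_\alpha|_6'+C\cD|a_\alpha|_6,\qquad|\langle\xi\rangle^{-1}t\partial_tA_\alpha|_2\lesssim|a_\alpha|_6 .
\end{equation}

We apply Lemma \ref{three} to all triples of atoms of $F$, labelling a triple by $1,2,3$. By \eqref{A}, the sum of the quantities $\Pi'$ is $O(M\cD)$. So
\[
\cN(F,F,F)=\sum[\mathsf N_0]_{y_1-y_2+y_3}+O_X(M\cD/T).
\]
Let $\chi_{jk}=\chi(y_{jk}/\ell)$. We insert in this sum the identity
\[
1=\chi_{12}(1-\tfrac12\chi_{32})+\chi_{32}(1-\tfrac12\chi_{12})+(1-\chi_{12})(1-\chi_{32}).
\]
By symmetry, the first two terms may be replaced by $\chi_{12}(2-\chi_{32})$.

\emph{Step 2: triples with a close pair.} Let $r_{12}\le2$. As an atom with centre $y_3$, the term $[\mathsf N_0]_{y_1-y_2+y_3}$ has the amplitude
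\[
\frac{2\pi\gamma}\tau\chi(\ell_0\eta_*)\chi(\ell_0\sigma_*)\,e^{-iy_{12}(\xi-\sigma_*)}A_1(\xi-\sigma_*)\overline{A_2(\xi-\sigma_*-\eta_*)}A_3(\xi-\eta_*).
\]
We multiply it by $\chi_{12}(2-\chi_{32})$, and compare the result with $A_3$ times the $(1,2)$ term of $V(t,y_3,\cdot)$. Both functions have $|\cdot|_2'$ seminorm $O((r_{12}\Pi+\Pi')/T)$.

To pass from the first to the second, we replace $\eta_*$ by $0$, then $y_{32}$ by $y_3-\frac12(y_1+y_2)$, and finally $A_1\overline{A_2}$ by $a_1\overline{a_2}$. The first two changes move the arguments by $O(\langle\xi\rangle^3r_{12}/\ell)$, and change $\chi_{32}$ by $O(r_{12})$. The last one removes the phase $\Theta(t,y_1,\cdot)-\Theta(t,y_2,\cdot)$, which is $O(r_{12})$ by \eqref{Theta}. So the two functions differ by $O(r_{12}\Pi/T)$ in $L^\infty$. Summing over the triples, we get
\begin{equation}\label{close}
\sum\chi_{12}(2-\chi_{32})[\mathsf N_0]_{y_1-y_2+y_3}=\sum_\alpha[V(t,y_\alpha,\cdot)A_\alpha]_{y_\alpha}+O_X(M\cD/T).
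\end{equation}

\emph{Step 3: separated triples.} Let $r_{12},r_{32}\ge1$ and $\Omega=y_{12}y_{32}$, so that $|\Omega|=Tr_{12}r_{32}$. Then
\[
i\mathsf N_0=-\partial_t\Big(\frac t\Omega e^{i\Omega/\tau}H\Big)+\frac1\Omega e^{i\Omega/\tau}\partial_t(tH).
\]
As in Lemma \ref{three}, $|\langle\xi\rangle e^{i\Omega/\tau}H|_3\lesssim\Pi$. We have $t\partial_t\eta_*=-\eta_*$ and $\ell|\eta_*|\lesssim\langle\xi\rangle^3r_{12}$, and similarly for $\sigma_*$. With \eqref{A}, this gives $|e^{i\Omega/\tau}\partial_t(tH)|_2\lesssim(r_{12}+r_{32})\Pi$. Define
\[
Z=-\sum(1-\chi_{12})(1-\chi_{32})\Big[\frac t\Omega e^{i\Omega/\tau}H\Big]_{y_1-y_2+y_3}.
\]
The sum of $(r_{12}^{-1}+r_{32}^{-1})\Pi$ over the separated triples is $O(M\cD)$. Together with \eqref{close}, this proves
\begin{equation}\label{res}
i\cN(F,F,F)=i\sum_\alpha[V(t,y_\alpha,\cdot)A_\alpha]_{y_\alpha}+\partial_tZ+O_X(M\cD/T).
\end{equation}
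It also gives $\|Z\|_X\lesssim M\cD$. The amplitudes of $Z$ can absorb a factor $\langle\xi\rangle$, so \eqref{W1}--\eqref{W3} yield $\|\cW Z\|_X\lesssim M\cD/T$.

\emph{Step 4: the error.} Let $e=g-F-Z$, with $g$ given by Theorem \ref{reform}. Then
\[
\|e(T)\|_X\lesssim M\cD,\qquad\|f-F\|_X+\|g-F\|_X\lesssim\|e\|_X+M\cD .
\]
By \eqref{W2}--\eqref{W4}, applied with $h=f-F$,
\[
\Big\|\cW F-\sum_\alpha[W^0(t,y_\alpha,\cdot)A_\alpha]_{y_\alpha}\Big\|_X\lesssim T^{-1}\big(M\cD+M^2\|e\|_X\big).
\]
By Lemma \ref{three}, $\cN(g,g,g)-\cN(F,F,F)$ obeys the same bound. Since $\partial_tA_\alpha=i(V+W^0)A_\alpha$, Theorem \ref{reform} and \eqref{res} give
\[
\|(\partial_t-i\cW)e\|_X\lesssim T^{-1}\big(M\cD+M^2\|e\|_X\big).
\]
The propagator is bounded by Lemma \ref{W}. So $\sup_I\|e\|_X\lesssim M\cD+M^2\sup_I\|e\|_X$, and the last term can be absorbed.
\end{proof}

\subsection{The uniform estimate}

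\begin{proof}[Proof of Theorem \ref{boot}]
Take $T_0=4^{k_0}$. By Proposition \ref{energy} and \eqref{Yemb}, $\|f(t)\|_{L^1}\lesssim\varepsilon$ for $t\le T_0$. This settles these times, and gives a decomposition \eqref{dec} of $f(T_0)$ with $\sum|a_\alpha|_6\le C_0\varepsilon$. We take $C_1\ge2C_0$.

Suppose that \eqref{dec} has been obtained at $T=4^k$. Denote the interaction rate by $\cD_k$, and set
\[
\mathsf m_k=\sum m_\alpha,\qquad\mathsf b_k=\sum|a_\alpha|'_6\qquad(\ell=2^k).
\]
If $4T\le t^*$, we decompose $f(4T)$ as follows. We keep the atoms $[A_\alpha(4T)]_{y_\alpha}$ of Proposition \ref{step}, and we add new atoms by applying Lemma \ref{atoms}(i) to $(f-F)(4T)$. Doubling $\ell$ divides the seminorm $|\cdot|_6'$ by at least two. So \eqref{A} gives
\begin{equation}\label{rec}
\mathsf m_{k+1}\le\mathsf m_k+CM\cD_k,\qquad\mathsf b_{k+1}\le\tfrac12\mathsf b_k+CM\cD_k .
\end{equation}

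Once an atom has been created, neither $y_\alpha$ nor $m_\alpha$ changes. Moreover,
\[
\sup_{r\ge0}\ \sum_{j\in\mathbb Z}\big(\omega(2^{-j}r)+\omega(4^{-j}r)\big)<\infty .
\]
Summing \eqref{D} over $k_0\le j\le k$, we therefore get
\[
\sum_{j\le k}\cD_j\le M\sum_{j\le k}\mathsf b_j+CM^2 .
\]
On the other hand, \eqref{rec} gives $\sum_{j\le k}\mathsf b_j\le2C_0\varepsilon+CM\sum_{j\le k}\cD_j$. For $M$ small, it follows that
\begin{equation}\label{sumD}
\sum_{j\le k}\cD_j\lesssim M^2,\qquad\mathsf m_{k+1}+\mathsf b_{k+1}\le C_0\varepsilon+CM^3\le M .
\end{equation}
Thus \eqref{dec} holds at time $4T$, and the induction continues. On each interval, Proposition \ref{step} and \eqref{A} give $\|f(t)\|_X\lesssim\mathsf m_k+\mathsf b_k+M\cD_k\lesssim\varepsilon+M^3$.
\end{proof}

\subsection{Asymptotics}

\begin{prop}\label{pasym}
If the hypotheses of Theorem \ref{boot} hold for every $t^*$, then \eqref{asym} and \eqref{phase} hold, with $|a_\infty|\lesssim M$.
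\end{prop}

\begin{proof}
By \eqref{sumD}, $\cD_k\to0$ and $\mathsf b_k\to0$. The sum of the $m_\alpha$ over all the atoms ever created is at most $M$. Let $\theta(t,\xi)$ be the continuous function which vanishes at $T_0$ and satisfies $\partial_t\theta=(V+W^0)(t,0,\xi)$ on each dyadic interval.

By \eqref{Theta}, the phases received in the $k$-th interval at the centres $y_\alpha$ and $0$ differ by $O(2^{-k}|y_\alpha|)$. So $e^{-i\theta}A_\alpha(t)$ converges uniformly for each $\alpha$. By dominated convergence in $\alpha$,
\begin{equation}\label{finf}
e^{-i\theta(t,\xi)}\hat f(t,\xi)\to f_\infty(\xi)\quad\text{uniformly},
\end{equation}
where $f_\infty$ is continuous and $|f_\infty|\le M$.

For $t\in[T,4T]$, let $a(t,\xi)=\sum_{|y_\alpha|\le T^{1/4}}e^{-iy_\alpha\xi}A_\alpha(t,\xi)$. Then
\begin{equation}\label{one}
f(t)=[a(t)]_0+h(t),\qquad|a|_6\lesssim M,\qquad|a|_6'+\|h\|_X\to0 .
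\end{equation}
We have $u=\Re\,p^{-s-1}e^{itp}f$, and the contribution of $h$ is $o(t^{-1/2})$ by \eqref{disp}.

Cut $a$ off by $\chi(\xi/R)$. By Lemma \ref{atoms}(ii), the error is $O(R^{-1}t^{-1/2})$. Let $\xi_*=-x/\sqrt{t^2-x^2}$ be the critical point of $tp(\xi)+x\xi$. If it does not exist, or if $|\xi_*|>3R$, two integrations by parts give $O_R(1/t)$. Otherwise write $a=a(\xi_*)+(a-a(\xi_*))$. We treat the first term by stationary phase. The second contributes $O_R(|a|_3't^{-1/2})$, by three integrations by parts with the operator $\mathcal L$ of the appendix. Letting $t\to\infty$ and then $R\to\infty$, and using \eqref{finf}, we get \eqref{asym} with
\[
a_\infty(x/t)=\frac{e^{i\pi/4}}{\sqrt{2\pi}}\,p(\xi_*)^{\frac12-s}f_\infty(\xi_*),\qquad\vartheta(t,x/t)=\theta(t,\xi_*).
\]

To prove \eqref{phase}, fix $\xi$. In \eqref{V} with $y=0$, for each pair $(\alpha,\beta)$, the product of the cut-off factors tends to $1$ and $\ell(\zeta_{\alpha\beta}-\xi)\to0$. By dominated convergence and \eqref{finf},
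\[
tV(t,0,\xi)\to2\pi\,p^3c(\xi,\xi,\xi)|f_\infty(\xi)|^2=-p^{-1}\Psi(\xi)\,|a_\infty(-p'(\xi))|^2 .
\]
It remains to see that $tW^0(t,0,\xi)\to0$. We insert \eqref{one} in $W^0$. The terms containing $h$ are $o(1/t)$, by the bilinear form of \eqref{bil}. In the remaining term, the phase $t(p(\xi_1)-p(\xi_2)-\eta p'(\xi))$ has an $\eta$-derivative of size at least $c\Lambda^{-3}T|\xi-\zeta|$. Two integrations by parts in $\eta$ bound this term, up to a factor $\Lambda^C$, by
\[
\ell_1^{-1}\int_{|\xi-\zeta|\ge1/\ell_0}\Big(\frac{\ell_1}{T|\xi-\zeta|}\Big)^2d\zeta\lesssim T^{-21/20}.\qedhere
\]
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{main}]
The data are $O(\varepsilon)$ in $H^N\times H^{N-1}$. By the local theory \cite[Ch.~6]{H}, there is a unique local solution, which can be continued as long as $\|\bu\|_\infty$ stays small. While this is the case, the estimates of Section 2 show that $f$ is continuous in time with values in $L^1$. So the left-hand side of \eqref{hyp} is continuous.

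Take $M=4C_1\varepsilon$, with $\varepsilon_0$ so small that $M\le M_0$ and $M^3\le\varepsilon$. Enlarging $C_1$ if necessary, \eqref{hyp} is strict at $t=0$, because $\|f(0)\|_{L^1}\lesssim\varepsilon$. Theorem \ref{boot} improves $M$ to $M/2$. By continuity, the solution is global and \eqref{hyp} holds for all times. Then \eqref{disp} gives \eqref{decay}, and Proposition \ref{pasym} gives the asymptotics.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nls}]
The flow is global and continuous on $L^2$ \cite{Ts}, and it preserves the Schwartz class. By approximation we may assume that $v_0$ is Schwartz.

With $p(\xi)=\xi^2/2$, the function $f=e^{-itp}\bar v$ satisfies exactly $\partial_tf=i\cN(f,f,f)$. Here $\cN$ is the oscillatory integral \eqref{N} with $\gamma=\pm(2\pi)^{-2}$, $\tau=t$, and all factors $\chi(\ell_0\,\cdot)$ replaced by $1$. The first bound of Lemma \ref{atoms}(ii) holds without the factor $p^{-3}$, since now $p''=1$.

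Sections 5.1--5.3 apply with $g=f$ and $\cW=R=0$. As $\gamma$ and $\tau$ are independent of $\xi$ and there are no frequency cut-offs, no power of $\langle\xi\rangle$ occurs. The terms $T^{-\delta}$ in $\Pi'$ and $\cD$, and the term $\omega(|y_{\alpha\beta}|/T)$, are absent. The remaining estimates are scale invariant, and therefore hold for all $T>0$.

We may thus start the induction at a time $T_0=4^{k_0}$ so small that $\|f(t)\|_{L^1}\le2\|v_0\|_{L^1}$ on $[0,T_0]$. The same continuity argument gives $\|f(t)\|_{X_{\sqrt t}}\lesssim\|v_0\|_{L^1}$, and the theorem follows from \eqref{disp}.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{atoms}]
The first two inequalities of (i) are immediate. If $y\in\ell\mathbb Z$, then $\varphi((\cdot-y)/\ell)h=[a]_y$, where $a$ has spectrum in $[-\ell,\ell]$. Bernstein's inequality gives $|a|_6\lesssim\|a\|_\infty$, whence the decomposition into atoms.

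Let $\tilde\varphi$ be supported in an interval of length $2\ell$, with $|\tilde\varphi^{(j)}|\lesssim\ell^{-j}$. We claim that
\[
\|\mathcal F(\tilde\varphi h)\|_\infty\lesssim\|\hat h\|_\infty,\qquad\|\mathcal F(\tilde\varphi h)\|_\infty\lesssim\ell\|e^{itp}h\|_\infty .
\]
The first bound holds because $\mathcal F\tilde\varphi$ is bounded in $L^1$. By duality, the second follows from $\|e^{itp}(e^{ix\xi}\tilde\varphi)\|_{L^1}\lesssim\ell$. To check this, translate and rescale. One has to bound the $\mathsf A$ norm of a Schwartz function of $z$ multiplied by $\exp\big(it(p(\xi+z/\ell)-p(\xi)-p'(\xi)z/\ell)\big)$. The derivative of this phase is at most $4|z|$, so the product is bounded in $H^1$.

Now let $h=[a]_y$ and $y'\in\ell\mathbb Z$. If $|y'-y|\le2\ell$, we apply the claim directly to $\varphi((\cdot-y')/\ell)$. Otherwise we write
\[
\varphi\Big(\frac{x-y'}\ell\Big)h=-\frac{\ell^2}{|y'-y|^2}\,\tilde\varphi\,[\ell^{-2}a'']_y,
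\]
with $\tilde\varphi$ as above. Summing over $y'$ gives $\|[a]_y\|_X\lesssim|a|_2$, as well as (iii).

For (ii), let $\phi=tp(\xi)+(x-y)\xi$ and $\rho=\phi'/\ell$. The operator $\mathcal L=(1+\rho^2)^{-1}(1-i\rho\,\ell^{-1}\partial_\xi)$ leaves $e^{i\phi}$ unchanged, and $\ell^{-j}\rho^{(j)}=O(1)$ for $j\ge1$. Two integrations by parts give
\[
\Big|\int e^{i\phi}p^{-3}a\,d\xi\Big|\lesssim|a|_2\int\langle\rho\rangle^{-2}p''\,d\xi\lesssim|a|_2\,\frac\ell t .
\]
The second bound of (ii) follows from the first, since $\int e^{i\phi}\phi'p^{-3}a\,d\xi=i\int e^{i\phi}(p^{-3}a)'\,d\xi$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{fresnel}]
By translation and scaling we may assume $\eta_*=\sigma_*=0$ and $\tau=1$. One has $\iint e^{-i\eta\sigma}d\eta\,d\sigma=2\pi$. In the integral of $A-A(0,0)$, we integrate by parts four times with the operator $(1+\eta^2+\sigma^2)^{-1}(1+i\sigma\partial_\eta+i\eta\partial_\sigma)$. The resulting integrand is bounded by $C\langle(\eta,\sigma)\rangle^{-3}\sum_{1\le j\le4}\|\nabla^jA\|_\infty$.
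\end{proof}

\end{document}
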